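\documentclass[12pt,a4paper]{article}
\usepackage[margin=0.9in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\HH}{\mathcal H}
\newcommand{\GG}{\mathcal G}
\newcommand{\UU}{\mathcal U}
\newcommand{\VV}{\mathcal V}
\newcommand{\EE}{\mathcal E}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\eps}{\varepsilon}

\title{Gapped quantum spin chains with arbitrary ground state degeneracy: a strict area law and a polynomial-time algorithm}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The known polynomial-time algorithms for gapped spin chains require a ground space of at most polynomial dimension. We remove this restriction: a ground state of any gapped chain, frustrated or not, can be approximated by a deterministic classical algorithm in polynomial time. We also prove that the maximally mixed ground state obeys an area law with a constant that depends neither on the degeneracy nor on the length of the chain. This removes the logarithmic correction from the bound of Arad, Firanko and Jain.
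\end{abstract}

\section{Introduction}

This paper concerns the entanglement and the computational complexity of ground states of quantum spin chains. Each of $n$ sites carries a finite-dimensional Hilbert space, and neighbouring sites interact. We assume that the ground space is separated from the rest of the spectrum by a gap that does not shrink with $n$. We assume nothing about its dimension $g$, which may be exponential in $n$. Such degeneracies occur when local constraints leave an extensive amount of freedom, or when a chain carries many edge or defect modes.

For $g=1$ the picture is complete. The ground state obeys an area law \cite{hastings,aklv}, it is short-range entangled \cite{dfc}, and it can be found in polynomial time \cite{lvv,huang}. For unique ground states, an area law has recently been obtained in two dimensions as well \cite{openai}. The algorithms were extended to bounded $g$ in \cite{huang,chubb} and to polynomial $g$ in \cite{alvv}; see also \cite{abrahamsen} for a class of trees. These extensions approximate the whole ground space, so their cost grows at least linearly with $g$.

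For large $g$, an individual ground state can be highly entangled, as the example $H=0$ shows. The natural candidate for an area law is then the maximally mixed ground state. Arad, Firanko and Jain \cite{afj} proved that its mutual information across a cut is $O(\log n)$, and that it is approximated by a matrix product operator of polynomial bond dimension. To our knowledge, two questions have remained open: whether the logarithm can be removed, and whether a ground state can be found efficiently. A Gibbs state is of no direct help here, because a gapped chain can have exponentially more states at energy $1$ than at energy $0$.

The present paper answers both questions affirmatively. The starting point is an idea that Carvalho, De Roeck and Jappens \cite{cdj} used to classify symmetry protected states. Since the largest Schmidt coefficient of their states is bounded below, the corresponding Schmidt vectors span a space of bounded dimension. They cut the chain by substituting these vectors for one half of the state, and they reconnect the result to the original state by a quasi-local operation.

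That argument uses decay of correlations in a single state, and a degenerate ground space offers no such state in advance. We therefore work with the ground space projection $P$ itself. The leading Schmidt vectors are replaced by the leading eigenvectors of the partial expectations $\langle\eta|P|\eta\rangle$, where $\eta$ is a vector outside a given interval. We show that boundedly many such eigenvectors suffice to replace the content of the interval in \emph{every} ground state, and that a quasi-local operation repairs the damage.

Several other ingredients are borrowed. The low-rank approximation of $P$ in operator norm is due to \cite{aklv,alvv}. Keeping one candidate for each value of some boundary data goes back to \cite{lvv}, and merging intervals along a binary tree to \cite{alvv}. The energy filter is that of quasi-adiabatic continuation \cite{hw}, and our control of simulated time evolution follows \cite{sie}.

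\section{Setup and Main Results}

Sections \ref{sec:ham}--\ref{sec:mps} fix the notation, which is standard. The results are stated in Section \ref{sec:main}.

\subsection{Hamiltonians}\label{sec:ham}

The chain is $\Lambda=\{1,\dots,n\}$ with $n\ge2$. Each site has a Hilbert space of dimension at most $d$. We write $\HH_X$ for the Hilbert space of $X\subset\Lambda$, and $\HH=\HH_\Lambda$. The Hamiltonian is
\[
H=\sum_{j=1}^{n-1}h_j,\qquad 0\le h_j\le 1,
\]
where $h_j$ acts on the sites $j,j+1$. Any bounded finite-range interaction takes this form after blocking, shifting and rescaling. The sum of the terms supported in $X$ is $H_X$, and its lowest eigenvalue is $e_X$. We put $E_0=e_\Lambda$.

\begin{definition}
Let $0<\Delta\le1$. The Hamiltonian is \emph{gapped} if, for some $0\le w\le\Delta/4$,
\[
\operatorname{spec}(H)\subset[E_0,E_0+w]\cup[E_0+\Delta,\infty).
\]
The spectral projection for $[E_0,E_0+w]$ is denoted by $P$, its range by $\GG$, and its rank by $g$. We call $\GG$ the ground space.
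\end{definition}

Exact degeneracy is the case $w=0$. From now on $H$ is gapped. No gap is assumed for the restrictions $H_X$. All constants depend only on $d$ and $\Delta$, unless another dependence is indicated, and the value of $C$ may change from line to line.

The orthogonal projection onto a subspace $\UU\subset\HH_X$ is $\Pi_\UU$. Operators are tensored with identities without comment. We write $X^{(r)}$ for the set of sites within distance $r$ of $X$, and $\partial_rX=X^{(r)}\cap(X^c)^{(r)}$.

\subsection{Entanglement}

The \emph{Schmidt rank} of an operator $K$ across $X$ is the least number of terms in a decomposition $K=\sum_iA_i\otimes B_i$, with $A_i$ acting on $X$ and $B_i$ on $X^c$. Schatten norms are written $\|\cdot\|_p$.

The maximally mixed ground state is $\rho=P/g$. Its canonical purification is the Hilbert--Schmidt unit vector
\[
P/\sqrt g\ \in\ \mathcal B(\HH_X)\otimes\mathcal B(\HH_{X^c}).
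\]
Let $\lambda_1\ge\lambda_2\ge\dots$ be its squared Schmidt coefficients. We write $S_\alpha(X)$ for the R\'enyi entropy of this probability distribution, so that $S_1(X)$ is its Shannon entropy.

\subsection{Matrix product states}\label{sec:mps}

A vector on an interval is a matrix product state (MPS) of bond dimension $D$ if its Schmidt rank at each bond is at most $D$. Matrix product operators (MPOs) are defined in the same way. Linear combinations, tensor products, inner products, two-site gates and Schmidt decompositions of MPSs can be computed at a cost polynomial in $n$, $D$ and the number of vectors involved \cite{vidal}. We measure cost by the number of arithmetic operations on complex numbers, and we charge $q^3$ for diagonalizing a $q\times q$ matrix. Constants and functions that depend only on $d$ and $\Delta$ are part of the algorithm.

\subsection{Main results}\label{sec:main}

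\begin{theorem}\label{thm:area}
Let $X$ be an interval, let $0<\delta\le1/2$, and put $L=2+\log(1/\delta)$. There is an operator $M$ whose Schmidt rank across $X$ is at most $\exp(CL^{3/4}\log L)$, such that
\[
\|P-M\|_p\le\delta\,\|P\|_p\qquad\text{for all }1\le p\le\infty .
\]
Consequently, $S_\alpha(X)\le C_\alpha$ for every $\alpha>0$, and the mutual information satisfies
\[
I(X:X^c)_\rho\le C .
\]
\end{theorem}

\begin{corollary}\label{cor:mpo}
Let $0<\delta\le1/2$ and $L=2+\log(n/\delta)$. There is an MPO $M$ of bond dimension $D\le\exp(CL^{3/4}\log L)$ with $\|\rho-MM^*/g\|_1\le3\delta$. Moreover, some unit vector in $\GG$ lies within distance $\delta$ of an MPS of bond dimension $D$.
\end{corollary}

These bond dimensions are $(n/\delta)^{o(1)}$, whereas those of \cite{afj} are polynomial.

\begin{theorem}\label{thm:alg}
For all $d$ and $\Delta$ there is a deterministic algorithm with the following property. Given the terms of a gapped Hamiltonian and $0<\delta\le1/2$, it returns a normalized MPS $\psi$ with
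\[
\langle\psi,H\psi\rangle\le E_0+w+\delta ,
\]
at cost at most $(n/\delta)^C$.
\end{theorem}

The output satisfies $\|(1-P)\psi\|^2\le(w+\delta)/\Delta$. For $w=0$ we thus obtain the ground energy and a ground state to any inverse-polynomial accuracy. The algorithm does not compute $g$ or the MPO of Corollary \ref{cor:mpo}. We have made no attempt to optimize the exponent $C$, which grows rapidly with $1/\Delta$.

\section{Schmidt decompositions of the ground space projection}\label{sec:area}

In this section we extend the lower bound on the largest Schmidt coefficient to degenerate ground spaces, and we prove Theorem \ref{thm:area}. Throughout, $X$ is an interval.

\subsection{Approximation in operator norm}

\begin{proposition}\label{prop:agsp}
For $0<\eps\le1/2$ there is an operator $K$ with $\|K-P\|\le\eps$ whose Schmidt rank across $X$ is at most
\[
\mathsf D(\eps)=\exp(CL^{3/4}\log L),\qquad L=2+\log(1/\eps).
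\]
\end{proposition}

This is the approximate ground state projector of \cite{aklv,alvv}. Appendix \ref{app:agsp} contains a proof in the form needed here. The important feature is that $\mathsf D(\eps)$ grows more slowly than every power of $1/\eps$.

For an operator $S$ on $X^c$, the \emph{slice} of $K$ by $S$ is $K_S=\Tr_{X^c}(K(1\otimes S))$. The slices form a vector space whose dimension is the Schmidt rank of $K$. The following is Auerbach's lemma.

\begin{lemma}\label{lem:auerbach}
Let $K$ have Schmidt rank at most $D$, and let $|\cdot|$ be any norm on its space of slices. Then $K=\sum_iA_i\otimes B_i$ with at most $D$ terms, where the $A_i$ are slices, $|A_i|\le1$, and
\[
|\Tr(SB_i)|\le|K_S|\qquad\text{for all }S .
\]
\end{lemma}
\begin{proof}
Among bases $(A_i)$ contained in the unit ball, choose one whose determinant has maximal modulus. By Cramer's rule, the coordinates of any slice $A$ in this basis have modulus at most $|A|$. The coordinates of $K_S$ are the numbers $\Tr(SB_i)$.
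\end{proof}

\subsection{Product vectors with a large overlap}

\begin{proposition}\label{prop:product}
There is a constant $\mu>0$ with the following property. Let $\UU\subset\HH_X$ and $\UU'\subset\HH_{X^c}$ be subspaces such that $\|P(\xi\otimes\eta)\|^2\le2\mu$ for all unit vectors $\xi\in\UU$ and $\eta\in\UU'$. Then $\|P(\Pi_\UU\otimes\Pi_{\UU'})\|\le1/4$.
\end{proposition}
\begin{proof}
Fix $\eps$ so small that $D=\mathsf D(\eps)$ satisfies $(D+1)\eps\le1/32$, and put $\mu=1/(64D)$. Let $K'$ be the compression to $\UU\otimes\UU'$ of the operator in Proposition \ref{prop:agsp}. Its Schmidt rank is at most $D$. By the Cauchy--Schwarz inequality, its matrix elements between unit product vectors have modulus at most $2\mu+\eps$. Hence $\|K'_S\|\le(2\mu+\eps)\|S\|_1$.

Lemma \ref{lem:auerbach}, applied with the operator norm, gives $\|K'\|\le D(2\mu+\eps)$. Therefore
\[
\|P(\Pi_\UU\otimes\Pi_{\UU'})\|^2\le\|K'\|+\eps\le1/16 . \qedhere
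\]
\end{proof}

Suppose that $g=1$ and that $\UU,\UU'$ are the full spaces. The proposition then says that the largest squared Schmidt coefficient of the ground state exceeds $2\mu$, which is the kind of bound used in \cite{cdj}. For the algorithm it is essential that the statement holds for arbitrary subspaces.

\subsection{Covering the ground space by products of subspaces}

Proposition \ref{prop:agsp} does not imply Theorem \ref{thm:area}, because the matrix rank of $K-P$ can be exponentially larger than $g$. We will multiply $K$ by a projection that has small Schmidt rank and matrix rank comparable to $g$.

To construct it we use normalized Ky Fan norms. For $t\ge0$, let $s_A(t)$ be the $(\lfloor t\rfloor+1)$-th largest singular value of $A$, or zero if there is none. For $0<u<\infty$, put
\begin{equation}\label{eq:kyfan}
\|A\|_{(u)}=\frac1u\int_0^us_A(t)\,dt=\max\big\{|\Tr(SA)|:\ \|S\|_1\le1,\ \|S\|\le1/u\big\}.
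\end{equation}
We also set $\|A\|_{(0)}=\|A\|$ and $\|A\|_{(\infty)}=0$. Then $\|A\|_{(u)}$ is continuous and non-increasing in $u\in[0,\infty]$. Since $s_A(u)\le\|A\|_{(u)}$, for each finite $u$ there is a projection $p$ with
\begin{equation}\label{eq:remove}
\operatorname{rank}p\le u,\qquad\|A(1-p)\|\le\|A\|_{(u)} .
\end{equation}

\begin{proposition}\label{prop:cover}
Let $0<\eps\le1/2$ and $D=\mathsf D(\eps)$. There are an integer $k\le1+D\log_2(1/\eps)$ and a projection $Z$ of Schmidt rank at most $k$ across $X$, such that
\[
\|P(1-Z)\|\le5kD^2\eps,\qquad\operatorname{rank}Z\le k^2D^2g/\eps .
\]
\end{proposition}
\begin{proof}
Let $K$ be as in Proposition \ref{prop:agsp}. On its space of slices $E$, consider the norms
\[
|A|_u=\max\big(\|A\|_{(u)},\ \eps\|A\|\big),\qquad u\in[0,\infty].
\]

\medskip\noindent\textbf{(a)} We first show that these norms change appreciably at only a few scales. Put $u_0=0$. If $u_{\alpha-1}<\infty$, let $u_\alpha$ be the largest element of $[u_{\alpha-1},\infty]$ such that
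\begin{equation}\label{eq:scales}
|A|_{u_{\alpha-1}}\le2D\,|A|_{u_\alpha}\qquad\text{for all }A\in E .
\end{equation}
Let $v(u)$ be the largest modulus of the determinant of a basis of $E$ contained in the unit ball of $|\cdot|_u$, computed relative to some fixed basis. The function $v$ is non-decreasing, and $v(\infty)\le\eps^{-D}v(0)$.

Suppose that $u_\alpha<\infty$. By continuity and compactness, there is $A\in E$ with $|A|_{u_\alpha}=1$ and $|A|_{u_{\alpha-1}}=2D$. Expand $A$ in a basis that attains $v(u_{\alpha-1})$. Some coefficient has modulus at least $2$. Exchanging the corresponding basis vector for $A$ gives $v(u_\alpha)\ge2v(u_{\alpha-1})$. It follows that $u_k=\infty$ for some $k\le1+D\log_2(1/\eps)$.

\medskip\noindent\textbf{(b)} Fix $1\le\alpha\le k$ and put $u'_\alpha=g/(\eps u_\alpha)$, so that $u'_k=0$. Let $S$ act on $X^c$, with $\|S\|_1\le1$ and $\|S\|\le1/u'_\alpha$. For $\alpha=k$ the second condition is void. We claim that $|K_S|_{u_\alpha}\le2\eps$.

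First, $\eps\|K_S\|\le\eps\|K\|\le2\eps$, which settles the case $\alpha=k$. Next, let $\alpha<k$, and let $S'$ act on $X$ with $\|S'\|_1\le1$ and $\|S'\|\le1/u_\alpha$. Then
\[
|\Tr((S'\otimes S)K)|\le\eps+\|S'\|\,\|S\|\,\Tr P\le2\eps .
\]
The claim now follows from \eqref{eq:kyfan}.

Apply Lemma \ref{lem:auerbach} with the norm $|\cdot|_{u_\alpha}$. By the claim and \eqref{eq:scales}, we obtain $K=\sum_iA_i\otimes B_i$ with
\[
\|A_i\|_{(u_{\alpha-1})}\le2D,\qquad\|B_i\|_{(u'_\alpha)}\le2\eps .
\]
Let $p_{\alpha-1}$ be the join of the projections that \eqref{eq:remove} assigns to the $A_i$, and let $p'_\alpha$ be the join of those assigned to the $B_i$. Their ranks are at most $Du_{\alpha-1}$ and $Du'_\alpha$, and
\begin{equation}\label{eq:corner}
\big\|P\,\big((1-p_{\alpha-1})\otimes(1-p'_\alpha)\big)\big\|\le\eps+D\cdot2D\cdot2\eps\le5D^2\eps .
\end{equation}
In particular, $p_0=0$ and $p'_k=0$.

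\medskip\noindent\textbf{(c)} Put $q_\alpha=p_0\vee\dots\vee p_\alpha$ for $\alpha<k$, put $q_k=1$, and define
\[
Z=\sum_{\alpha=1}^{k}(q_\alpha-q_{\alpha-1})\otimes p'_\alpha .
\]
The last summand vanishes. Each of the others has rank at most $kDu_\alpha\cdot Du'_\alpha=kD^2g/\eps$. This proves the rank bound. Finally,
\[
1-Z=\sum_{\alpha=1}^k(q_\alpha-q_{\alpha-1})\otimes(1-p'_\alpha),
\]
and each summand is dominated by the corresponding projection in \eqref{eq:corner}.
\end{proof}

\subsection{Proof of the area law}

\begin{proof}[Proof of Theorem \ref{thm:area}]
Take $Z$ from Proposition \ref{prop:cover}, and take $K'$ from Proposition \ref{prop:agsp} with accuracy $\eps^2$. The operator $M=K'Z$ has Schmidt rank at most $k\,\mathsf D(\eps^2)$. Since $P(1-Z)$ has matrix rank at most $g$,
\[
\|P-M\|_p\le\|P(1-Z)\|\,g^{1/p}+\eps^2(\operatorname{rank}Z)^{1/p}\le6k^2D^2\eps\,g^{1/p}.
\]
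We have $6k^2D^2\le C\eps^{-1/2}$, so the choice $\eps=(\delta/C)^2$ proves the first assertion.

For $p=2$, this assertion says that the sum of the $\lambda_j$ with $j>\exp(CL^{3/4}\log L)$ is at most $\delta^2$. Hence $\lambda_j\le C_qj^{-q}$ for every $q>0$. This bounds $S_\alpha(X)$ for $0<\alpha<1$, and monotonicity in $\alpha$ gives the other cases. The purification has mutual information $2S_1(X)$, and mutual information does not increase under partial traces. Thus $I(X:X^c)_\rho\le2S_1(X)$.
\end{proof}

We record a fact about truncations that will be used twice. Discarding Schmidt vectors at one bond amounts to applying a projection, and this projection can be placed on either side of that bond. Relative to any other bond, it is therefore a contraction acting on one side. Hence \emph{a truncation increases no Schmidt coefficient at any bond}.

\begin{proof}[Proof of Corollary \ref{cor:mpo}]
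Truncate the vector $P/\sqrt g$ to rank $D$ at each bond in turn. By Theorem \ref{thm:area} with accuracy $\delta/n$, and the fact just noted, each step causes an error of at most $\delta/n$. We obtain an MPO $M$ with $\|P-M\|_2\le\delta\sqrt g$. H\"older's inequality gives $\|P-MM^*\|_1\le3\delta g$.

Summing over a product basis, we have $\sum_\sigma\|(P-M)\sigma\|^2\le\delta^2\sum_\sigma\|P\sigma\|^2$. Some basis vector $\sigma$ therefore satisfies $P\sigma\ne0$ and $\|(P-M)\sigma\|\le\delta\|P\sigma\|$. The required vectors are $P\sigma/\|P\sigma\|$ and $M\sigma/\|P\sigma\|$.
\end{proof}

\section{Technical Preliminaries}

We collect the tools needed in Section \ref{sec:alg}. Fix a Schwartz function $f$ whose transform $\hat f(x)=\int f(t)e^{itx}dt$ is smooth, equals $1$ for $|x|\le\Delta/4$, and vanishes for $|x|\ge3\Delta/4$. Put $b=\int|f|$. The gap assumption implies
\begin{equation}\label{eq:filter}
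P=\hat f(H-e)\qquad\text{whenever }E_0\le e\le E_0+\Delta/4 .
\end{equation}

\subsection{Locality of the dynamics}

The next lemma is a standard consequence of the Lieb--Robinson bound \cite{lr}; compare \cite{osborne}.

\begin{lemma}\label{lem:lr}
For all $T,\eps>0$ there is $r$ with the following property. For every interval $X$ there is a continuous family of unitaries $\Gamma_t$, supported in $\partial_rX$, such that
\[
\|e^{itH}-e^{itH_X}e^{itH_{X^c}}\Gamma_t\|\le\eps,\qquad|t|\le T .
\]
\end{lemma}
\begin{proof}
Write $H=H'+h$ with $H'=H_X+H_{X^c}$, so that $h$ consists of at most two terms. The unitary $e^{-itH'}e^{itH}$ has the time-dependent generator $e^{-itH'}he^{itH'}$. By the Lieb--Robinson bound, this generator changes by at most $Ce^{C|t|-r}$ if we keep only those terms of $H'$ that are supported in $\partial_rX$. Let $\Gamma_t$ be generated by the modified operator. Duhamel's formula bounds the error by $CTe^{CT-r}$.
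\end{proof}

\subsection{Local operations on the ground space}

\begin{definition}
An \emph{operation on} $Y\subset\Lambda$ is a contraction $V:\HH\to\HH\otimes\EE$ of the form $V_Y\otimes1_{Y^c}$, where $\EE$ is a finite-dimensional auxiliary space. It has \emph{fidelity at least} $c$ if
\[
PV^*PVP\ge c^2P,
\]
that is, if $\|PV\psi\|\ge c\|\psi\|$ for all $\psi\in\GG$.
\end{definition}

When operations are composed, their auxiliary spaces are tensored. The fidelity bound is an operator inequality, so it also holds for vectors in $\GG\otimes\EE'$. Operations appear only in the analysis, and the algorithm never computes them.

An operation of positive fidelity can be repaired at the price of a bounded increase of its support.

\begin{lemma}\label{lem:repair}
For each $c>0$ there is $r$ with the following property. Let $V$ be an operation on an interval $Y$ with fidelity at least $c$. Then there are an operator $G$ on $\GG$ and an operation $V^\sharp$ on $Y^{(r)}$ such that $\|G\|\le1/c$, the map $PVG$ is isometric on $\GG$, and
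\[
\|V^\sharp\psi-PVG\psi\|\le\|\psi\|/200,\qquad\psi\in\GG .
\]
\end{lemma}
\begin{proof}
Put $\widetilde V=\int f(t)e^{itH}Ve^{-itH}dt$. A matrix element of $V$ between energies $E$ and $E'$ is multiplied by $\hat f(E-E')$. Hence $\widetilde VP=P\widetilde V=PVP$.

Define
\[
\Phi(A)=A\,\gamma(A^*A),\qquad\gamma(x)=\max(x,c^2)^{-1/2}.
\]
The operator $\Phi(A)$ is always a contraction. The operator $\widetilde V^*\widetilde V$ commutes with $P$, and on $\GG$ it equals $PV^*PVP\ge c^2$. Thus $\Phi(\widetilde V)=PVG$ on $\GG$, where $G=(PV^*PVP)^{-1/2}$. This map is isometric.

Approximating $\gamma$ by polynomials shows that $\Phi$ is uniformly norm continuous on $\{\|A\|\le b\}$, independently of the dimensions. It therefore suffices to approximate $\widetilde V$ in norm, to any fixed accuracy, by a map $\widetilde V'$ of norm at most $b$ that acts on $Y^{(r)}$. We can then put $V^\sharp=\Phi(\widetilde V')$.

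Restrict the integral to $|t|\le T$, and apply Lemma \ref{lem:lr} to the interval $X=Y^{(r)}$. Since $\partial_rX$ is disjoint from $Y$, both $\Gamma_t$ and $H_{X^c}$ commute with $V$. So $\widetilde V'=\int_{-T}^Tf(t)e^{itH_X}Ve^{-itH_X}dt$ has the required properties when $T$ and $r$ are large enough.
\end{proof}

\subsection{A finite list of operators on an interval}

Let $X$ be an interval. We have $H\ge H_X+H_{X^c}$ and $E_0\le e_X+e_{X^c}+2$. Every unit vector in $\GG$ therefore satisfies $\langle H_X-e_X\rangle\le2+w\le3$. By Markov's inequality,
\begin{equation}\label{eq:markov}
\|\mathbf 1(H_X-e_X>u)\,P\|^2\le3/u .
\end{equation}
We call a number $e$ \emph{admissible} for $X$ if $e\le e_X\le e+101$.

\begin{lemma}\label{lem:list}
For each $\eps>0$ there are $r$ and a finite set $\mathcal F$ of smooth, compactly supported functions, bounded by $1$, with the following property. Let $X$ be an interval and let $e$ be admissible for $X$. Let $(A_a)$ enumerate the operators
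\[
F(H_X-e)\,W,
\]
where $F\in\mathcal F$ and $W$ is a product of on-site matrix units on $X\cap\partial_rX$. Then there are operators $B_a$ on $X^c$ such that $\|B_a\|\le b$ and
\[
\Big\|P-\sum_aA_a\otimes B_a\Big\|\le\eps .
\]
\end{lemma}

The list has at most $|\mathcal F|d^{4r}$ entries. We pad it with zeros to exactly this length. Note that the $A_a$ depend only on $H_X$ and $e$.

\begin{proof}
Choose a smooth, compactly supported $\chi$ with values in $[0,1]$ that equals $1$ on $[0,101+u]$. By \eqref{eq:markov}, we have $\|P-\chi(H_X-e)P\|\le\eps/3$ if $u$ is large enough.

Put $F_t(x)=\chi(x)e^{itx}$. By \eqref{eq:filter} and Lemma \ref{lem:lr}, for suitable $T$ and $r$ the operator $\chi(H_X-e)P$ is within $\eps/3$ of
\[
\int_{-T}^Tf(t)\,e^{it(e-E_0)}\,F_t(H_X-e)\,e^{itH_{X^c}}\,\Gamma_t\,dt .
\]
The map $t\mapsto F_t$ is continuous in the supremum norm. At the cost of another $\eps/3$, we may replace each $F_t$ by a nearby member of a fixed finite set $\mathcal F$. Finally, expand $\Gamma_t=\sum_WW\otimes\Gamma_{t,W}$, where $\|\Gamma_{t,W}\|\le1$, and collect the factors acting on $X^c$.
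\end{proof}

\subsection{Time evolution of matrix product states}

For a vector $\psi$ on an interval, let $\nu_j(\psi)$ be the sum of its Schmidt coefficients (not squared) at the bond $j$. Let $\nu(\psi)$ be the maximum of $\|\psi\|$ and all the $\nu_j(\psi)$. These quantities are norms. For a subspace $\UU$, let $\nu(\UU)$ be the supremum of $\nu$ over its unit vectors. Truncating $\psi$ to rank $D$ at the bond $j$ causes an error of at most $\nu_j(\psi)/\sqrt D$.

The following argument is taken from \cite{sie}.

\begin{lemma}\label{lem:tebd}
Let $\xi\in\HH_X$ be an MPS with $\|\xi\|\le1$ and $\nu(\xi)\le\nu_*$, where $\nu_*\ge1$. Given $t\in\mathbb R$ and $0<\zeta\le1$, one can compute an MPS $v$ such that
\[
\|v-e^{itH_X}\xi\|\le\zeta,\qquad\nu(v)\le e^{d^2|t|}\nu(\xi).
\]
Its bond dimension is at most $(n\nu_*e^{|t|}/\zeta)^C$. The cost is polynomial in this number and in the bond dimension of $\xi$.
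\end{lemma}
\begin{proof}
Replace $e^{itH_X}$ by $(\prod_je^{ith_j/q})^q$, which causes an error of at most $n^2t^2/q$. Truncate all bonds of $\xi$ to rank $D$. Then apply the gates one at a time, and truncate the affected bond to rank $D$ after each gate.

The term $h_j$ is a sum of at most $d^2$ products of contractions. So the gate $e^{ith_j/q}$ multiplies $\nu_j$ by at most $e^{d^2|t|/q}$, and it leaves the other $\nu_i$ unchanged. Truncations increase no $\nu_i$. This proves the bound on $\nu(v)$, for any value of $D$. Since the gates are unitary, the errors add, and the total is at most
\[
n^2t^2/q+n(q+1)\,\nu_*e^{d^2|t|}/\sqrt D .
\]
Choose $q$, and then $D$, so that each summand is at most $\zeta/2$.
\end{proof}

Let $F$ be a fixed smooth, compactly supported function, and let $\kappa>0$ be fixed. Cut off the Fourier integral of $F$ and replace it by a Riemann sum with mesh of order $1/n$. This gives a function
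\begin{equation}\label{eq:fourier}
\widetilde F(x)=\sum_jc_je^{it_jx},\qquad|t_j|\le C,\quad\sum_j|c_j|\le C,
\end{equation}
with $|F-\widetilde F|\le\kappa/2$ on $[-n,n]$. There are at most $Cn$ times $t_j$, and they are integer multiples of the mesh. Here, and in the next statement, $C$ also depends on $F$ and $\kappa$.

We say that a subspace $\UU\subset\HH_X$ is \emph{given with size} $Q$ if an orthonormal basis of MPSs is given, and $\dim\UU$, $\nu(\UU)$ and the bond dimensions are all at most $Q$.

\begin{corollary}\label{cor:compute}
Let $\UU$ be given with size $Q$, let $\nu(\UU)\le\nu_*$, and let $e\in[0,n]$. Let $W$ be a product of on-site contractions, and put $A=F(H_X-e)W$. At cost $(nQ\nu_*)^C$ one can compute
\begin{enumerate}
\item[(i)] the compression of $A$ to $\UU$, up to an error $\kappa$ in operator norm;
\item[(ii)] for a given unit vector $\xi\in\UU$, an MPS $v$ of bond dimension at most $(n\nu_*)^C$ with $\|v-A\xi\|\le\kappa$ and $\nu(v)\le C\nu(\UU)$.
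\end{enumerate}
\end{corollary}
\begin{proof}
The operator $W$ does not increase $\nu$. For (ii), apply Lemma \ref{lem:tebd} to each term of \eqref{eq:fourier}. For (i), do the same for each basis vector, with accuracy $\kappa/(CQ)$, and take inner products.
\end{proof}

\begin{lemma}\label{lem:offset}
Let $\UU\subset\HH_X$ be given with size $Q$, and suppose that $\|P\Pi_\UU\|\ge3/4$. Then an admissible $e\in[0,n]$ can be computed at cost $(nQ)^C$.
\end{lemma}
\begin{proof}
Fix a smooth $\theta$ with values in $[0,1]$ that equals $1$ on $[-100,100]$ and vanishes outside $[-101,101]$. For $e=0,1,\dots,n$, compute $a(e)=\|\Pi_\UU\theta(H_X-e)\Pi_\UU\|$ to within $0.1$. Return the smallest $e$ for which the computed value exceeds $0.2$.

Some unit vector $\psi\in\GG$ has $\|\Pi_\UU\psi\|\ge3/4$. By \eqref{eq:markov},
\[
\|\Pi_\UU\mathbf 1(H_X-e_X\le99)\|\ge3/4-\sqrt{3/99}>0.57 .
\]
Hence $a(\lfloor e_X\rfloor)>0.32$, so the returned number $e$ exists and $e\le e_X$. It also satisfies $a(e)>0$, which forces $e_X\le e+101$.
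\end{proof}

\section{The Algorithm}\label{sec:alg}

In this section we prove Theorem \ref{thm:alg}. For each interval in a binary hierarchy we compute a small subspace. This subspace need not nearly contain any ground state chosen in advance. Instead, we require that every ground state can be moved into it by acting near the interval.

\begin{definition}
A subspace $\VV\subset\HH_X$ is \emph{$m$-representative} if there is an operation $V$ on $X^{(m)}$ with $\Pi_\VV V=V$ and fidelity at least $0.99$.
\end{definition}

The full space $\HH_X$ is $0$-representative, with $V=1$.

\subsection{Replacing an interval by leading eigenvectors}

For a unit vector $\eta\in\HH_{X^c}$, let $P_\eta=\langle\eta|P|\eta\rangle$, which is an operator on $\HH_X$. Suppose that $g=1$ and that $\eta$ is a leading Schmidt vector of the ground state. Then the leading eigenvector of $P_\eta$ is the matching Schmidt vector on $X$. In general we do not know which $\eta$ will be needed, so we prepare for all of them.

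Given unit vectors $\xi_1,\dots,\xi_N\in\HH_X$, define an isometric operation $R$ on $X$ by
\begin{equation}\label{eq:R}
R(\zeta\otimes\eta)=\frac1{\sqrt N}\sum_{y=1}^N(\xi_y\otimes\eta)\otimes(\zeta\otimes|y\rangle),\qquad\zeta\in\HH_X,\ \eta\in\HH_{X^c}.
\end{equation}
Its auxiliary space is $\HH_X\otimes\mathbb C^N$. It moves the content of $X$ to the auxiliary space and inserts one of the $\xi_y$.

\begin{proposition}\label{prop:select}
There are constants $N$ and $c>0$ with the following property. Let $\UU\subset\HH_X$ be given with size $Q$, together with an admissible $e\in[0,n]$. At cost $(nQ)^C$ one can compute unit vectors $\xi_1,\dots,\xi_N\in\UU$ such that $\|PR\Psi\|\ge c$ for every $\Psi\in\UU\otimes\HH_{X^c}\otimes\EE$ with $\|\Psi\|\le1$ and $\|P\Psi\|\ge3/4$.
\end{proposition}
\begin{proof}
Let $\mu$ be as in Proposition \ref{prop:product}, and let $(A_a)$ be the list of Lemma \ref{lem:list} for accuracy $\mu/6$. For every unit vector $\eta$, the numbers $z_a=\langle\eta,B_a\eta\rangle$ satisfy
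\[
|z_a|\le b,\qquad\Big\|P_\eta-\sum_az_aA_a\Big\|\le\mu/6 .
\]
Fix a $\mu/6$-net $z^1,\dots,z^N$ of the polydisc $\{|z_a|\le b\}$ in the $\ell^1$ metric. Its cardinality $N$ is a constant. By Corollary \ref{cor:compute}, we can compute Hermitian operators $G_y$ on $\UU$ that are within $\mu/6$ of the compressions of $\operatorname{Re}\sum_az^y_aA_a$. Let $\xi_y$ be a unit eigenvector for the largest eigenvalue of $G_y$.

For each $\eta$, some $G_y$ is within $\mu/2$ of the compression of $P_\eta$. Therefore
\begin{equation}\label{eq:top}
\max_{\xi\in\UU,\ \|\xi\|=1}\|P(\xi\otimes\eta)\|^2\le\max_y\|P(\xi_y\otimes\eta)\|^2+\mu .
\end{equation}

By \eqref{eq:R}, we have $R^*PR=1_X\otimes T$, where
\[
T=\frac1N\sum_y\langle\xi_y|P|\xi_y\rangle
\]
is a positive operator on $X^c$. Let $\UU'$ be its spectral subspace for $[0,\mu/N]$. For a unit vector $\eta\in\UU'$, the right-hand side of \eqref{eq:top} is at most $2\mu$. Proposition \ref{prop:product} gives $\|P(\Pi_\UU\otimes\Pi_{\UU'})\|\le1/4$.

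For $\Psi$ as in the statement, it follows that
\[
\|(1-\Pi_{\UU'})\Psi\|\ge\|P\Psi\|-\|P\Pi_{\UU'}\Psi\|\ge1/2 .
\]
Hence $\|PR\Psi\|^2=\langle\Psi,T\Psi\rangle\ge\mu/(4N)$. We may take $c=\sqrt{\mu/(4N)}$.
\end{proof}

\subsection{Restoring the fidelity}

After the replacement, the fidelity is only $c$. The next proposition brings it back to $0.99$. The dimension of the resulting subspace does not depend on that of the input.

\begin{proposition}\label{prop:step}
There are constants $r_0\ge1$ and $N_0$ with the following property. Let $\UU\subset\HH_X$ be given with size $Q$, and let $\nu(\UU)\le\nu_*$. Suppose that some operation $V$ on $X^{(m)}$ has $\Pi_\UU V=V$ and fidelity at least $3/4$. At cost $(nQ\nu_*)^C$, and without knowing $V$, one can compute an orthonormal basis of a subspace $\VV\subset\HH_X$ such that
\begin{enumerate}
\item[(i)] $\VV$ is $(m+r_0)$-representative;
\item[(ii)] $\dim\VV\le N_0$ and $\nu(\VV)\le C\nu(\UU)$;
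\item[(iii)] the basis vectors are MPSs of bond dimension at most $(n\nu_*)^C$.
\end{enumerate}
\end{proposition}
\begin{proof}
The hypothesis implies $\|P\Pi_\UU\|\ge3/4$. Compute an admissible $e$ by Lemma \ref{lem:offset}, and then the vectors $\xi_y$ of Proposition \ref{prop:select}. The operation $RV$ acts on $X^{(m)}$ and has fidelity at least $c$.

Now let $(A_a)_{a\le N'}$ be the list of Lemma \ref{lem:list} for accuracy $c/400$. Put
\[
N_0=NN',\qquad\kappa=\frac{c}{800\,bN_0}.
\]
By Corollary \ref{cor:compute}, compute MPSs $v_{a,y}$ with $\|v_{a,y}-A_a\xi_y\|\le\kappa$ and $\nu(v_{a,y})\le C\nu(\UU)$. Let $\VV$ be spanned by the eigenvectors of
\[
\sum_{a,y}|v_{a,y}\rangle\langle v_{a,y}|
\]
with eigenvalue at least $\kappa^2$. An orthonormal basis is obtained by diagonalizing the Gram matrix of the $v_{a,y}$. Every unit vector in $\VV$ is a linear combination of these $N_0$ vectors whose coefficients have $\ell^2$ norm at most $1/\kappa$. This proves (ii) and (iii).

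It remains to prove (i). By construction, $\|(1-\Pi_\VV)v_{a,y}\|\le\kappa$. Hence $\|(1-\Pi_\VV)A_a\xi_y\|\le2\kappa$. Inserting the expansion of $P$ from Lemma \ref{lem:list} and the formula \eqref{eq:R}, we find
\begin{equation}\label{eq:support}
\|(1-\Pi_\VV)PR\|\le c/400+2\kappa bN_0=c/200 .
\end{equation}
Apply Lemma \ref{lem:repair} to $RV$, and let $r_0\ge1$ be a radius that it allows for this value of $c$. We obtain an operator $G$ and an operation $V^\sharp$ on $X^{(m+r_0)}$.

Let $\psi\in\GG$ be a unit vector. Then $\Psi=PRVG\psi$ is a unit vector with $P\Psi=\Psi$, and $\|V^\sharp\psi-\Psi\|\le1/200$. By \eqref{eq:support} and $\|G\|\le1/c$, we also have $\|(1-\Pi_\VV)\Psi\|\le1/200$. Therefore $\|\Pi_\VV V^\sharp\psi-\Psi\|\le1/100$, and the operation $\Pi_\VV V^\sharp$ has fidelity at least $0.99$.
\end{proof}

\subsection{Merging intervals}

Put $\ell=r_0\lceil\log_2n\rceil$. We divide $\Lambda$ recursively. An interval $X$ with at most $\ell+1$ sites is a \emph{leaf}. Any longer interval is written as a union of consecutive intervals
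\[
X=X'\cup Y\cup X'',\qquad|Y|=\ell,\qquad1\le|X'|,|X''|\le|X|/2 .
\]
The children of $X$ are $X'$ and $X''$, and the buffer $Y$ is not divided further. The resulting tree has at most $n$ nodes. Its height is at most $\log_2n$, where leaves have height $0$.

For a leaf, put $\VV_X=\HH_X$. For any other node, let $\VV_X$ be the subspace that Proposition \ref{prop:step} computes from
\[
\UU_X=\VV_{X'}\otimes\HH_Y\otimes\VV_{X''}.
\]

\begin{proposition}\label{prop:tree}
If $X$ has height $j$, then $\VV_X$ is $jr_0$-representative. All these subspaces can be computed, and are given with size $n^C$, at total cost $n^C$.
\end{proposition}
\begin{proof}
We prove the first claim by induction on $j$. It is clear for leaves. Let $V'$ and $V''$ be operations for the two children, and put $m=(j-1)r_0$. Since $m\le\ell$, the operation $V''$ does not act on $X'$, and so it commutes with $\Pi_{\VV_{X'}}$. Hence $V=V''V'$ is an operation on $X^{(m)}$ with $\Pi_{\UU_X}V=V$. For a unit vector $\psi\in\GG$,
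\[
\|PV\psi\|\ge\|PV''PV'\psi\|-\|(1-P)V'\psi\|\ge0.99^2-\sqrt{1-0.99^2}>3/4 .
\]
Proposition \ref{prop:step} applies and completes the induction.

We turn to the cost. A leaf space has dimension at most $d^{\ell+1}\le n^C$, and any other $\VV_X$ has dimension at most $N_0$. Thus $\dim\UU_X\le n^C$. To bound $\nu(\UU_X)$, consider a unit vector in $\UU_X$ and distinguish two kinds of bonds.

If the bond lies inside a child that is not a leaf, expand the vector in an orthonormal basis of that child's subspace. This bounds its nuclear norm $\nu_i$ at the bond by $\sqrt{N_0}$ times the value of $\nu$ for that subspace. At every other bond, its Schmidt rank is at most $N_0d^{2\ell+1}$. Therefore
\[
\nu(\UU_X)\le\sqrt{N_0}\,\max\big(\nu(\VV_{X'}),\ \nu(\VV_{X''}),\ d^{\ell+1}\big).
\]
Together with Proposition \ref{prop:step}(ii), this bounds all values of $\nu$ by
\[
\nu_*=C^{\log_2n}\,d^{\ell+1}\le n^C .
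\]
The constant in (ii) does not depend on $\nu_*$, so we may use this value of $\nu_*$ at every node. By (iii), all bond dimensions are then at most $n^C$, whatever the bond dimensions of the children were. Each node costs at most $n^C$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:alg}}

Compute $\VV_\Lambda$ by Proposition \ref{prop:tree}. Since $\|P\Pi_{\VV_\Lambda}\|\ge0.99$, some vector $u$ of its orthonormal basis satisfies $\|Pu\|\ge n^{-C}$.

Let $\widetilde F$ be a function of the form \eqref{eq:fourier} that is within $1/4$ of $\hat f$ on $[-n,n]$. Its $k$-th power is again a sum of exponentials. It has at most $Cnk$ terms, its times are bounded by $Ck$, and its coefficients have $\ell^1$ norm at most $C^k$. For each basis vector $u$ and each $e\in\frac\Delta4\mathbb Z\cap[0,n]$, use Lemma \ref{lem:tebd} to compute an MPS $\psi_{u,e}$ with
\[
\|\psi_{u,e}-\widetilde F(H-e)^ku\|\le4^{-k}.
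\]
The total cost is $(ne^k)^C$. Normalize the nonzero candidates, and return one of lowest energy.

Consider the candidate with $\|Pu\|\ge n^{-C}$ and $E_0\le e\le E_0+\Delta/4$. By \eqref{eq:filter}, we have $|\widetilde F(H-e)|\ge3/4$ on $\GG$ and $|\widetilde F(H-e)|\le1/4$ on $\GG^\perp$. Hence
\[
\|P\psi_{u,e}\|\ge(3/4)^kn^{-C}-4^{-k},\qquad\|(1-P)\psi_{u,e}\|\le2\cdot4^{-k}.
\]
For $k=\lceil C\log(n/\delta)\rceil$ with $C$ large enough, the normalized candidate has weight at most $\delta/n$ on $\GG^\perp$. Since $0\le H\le n$, its energy is at most $E_0+w+\delta$. The same bound holds for the returned vector, and the cost is $(n/\delta)^C$. \qed

\appendix

\section{Approximate ground state projectors}\label{app:agsp}

We prove Proposition \ref{prop:agsp}. The method is that of \cite{aklv}, and the energy estimate is of the type proved in \cite{akl}. We compress the Hamiltonian instead of truncating it, so that the min-max principle preserves the gap for any $g$.

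\subsection{Folding}

Let $X=[x,x']$. Group together the sites $j$ on which $\min(j-x,x'-j)$ takes the same value $i$, and insert one-dimensional sites for the remaining $i\in\mathbb Z$. This gives a chain with on-site dimension at most $d^2$, in which $X=\{i\ge0\}$. Moreover, $H=\sum_ik_i$, where $k_i$ acts on the sites $i,i+1$ and $0\le k_i\le2$.

Let $I$ be a set of $s\ge1$ consecutive bonds that contains the cut, and put $H_I=\sum_{i\in I}k_i$. The remaining terms sum to $H_-+H_+$, acting to the left and to the right of $I$, respectively. Shift $H_\pm$ so that their lowest eigenvalues vanish, and put $H_0=H_-+H_+$. With this normalization, $H=H_0+H_I$ and $0\le E_0\le2s$.

\subsection{Compression to bounded energy}

A nested commutator of $k_i$ with $j$ local terms is supported on at most $j+2$ consecutive sites, so it overlaps at most $j+3$ terms. Hence $\|\mathrm{ad}_{H_0}^{\,m}(k_i)\|\le4^m(m+2)!$. For $\lambda=1/20$, this gives
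\[
\|e^{\lambda H_0}H_Ie^{-\lambda H_0}\|\le2s(1-4\lambda)^{-3}\le4s .
\]
The operator $\Theta=e^{\lambda H_0}P$ satisfies
\[
H_0\Theta=\Theta HP-e^{\lambda H_0}H_Ie^{-\lambda H_0}\Theta .
\]
Thus $\|H_0\Theta\|\le7s\|\Theta\|$, and so $\|\mathbf 1(H_0>14s)\Theta\|\le\|\Theta\|/2$. It follows that $\|\Theta\|\le2e^{14\lambda s}\le2e^s$. For $t\ge1$ and $\Pi=\mathbf 1(H_-\le t)\,\mathbf 1(H_+\le t)$, we conclude that
\[
\|(1-\Pi)P\|\le\gamma:=2e^{s-t/20}.
\]

Let $\widetilde H$ be the compression of $H-E_0$ to the range of $\Pi$. Then $0\le\widetilde H\le2(t+s)$. Since $\Pi$ commutes with $H_0$, we have $\Pi H(1-\Pi)=\Pi H_I(1-\Pi)$. For a unit vector $\psi\in\GG$, this implies
\[
\langle\Pi\psi,\widetilde H\Pi\psi\rangle\le w+2s\gamma,\qquad\|\Pi\psi\|^2\ge1-\gamma^2 .
\]
Suppose that $s\gamma/\Delta$ is sufficiently small. By the min-max principle, $\widetilde H$ then has exactly $g$ eigenvalues in $[0,\Delta/2]$, and all its other eigenvalues are at least $\Delta$. Let $\widetilde P$ be the spectral projection for $[0,\Delta/2]$. The operator $J=(\Pi-\widetilde P)P$ satisfies
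\[
\widetilde HJ=J(H-E_0)P-(\Pi-\widetilde P)H_I(1-\Pi)P .
\]
Hence $\Delta\|J\|\le w\|J\|+2s\gamma$. Since $P$ and $\widetilde P$ have the same rank,
\begin{equation}\label{eq:close}
\|P-\widetilde P\|=\|(1-\widetilde P)P\|\le\gamma+\|J\|\le5s\gamma/\Delta .
\end{equation}
Choose $s=\lceil L^{3/4}\rceil$ and $t=CL$, with $C$ so large that the smallness assumption holds and the right-hand side of \eqref{eq:close} is at most $\eps/2$.

\subsection{Polynomial approximation}

Put $B=2(t+s)$. There is an even function on $[-1,1]$, with Lipschitz constant $C\sqrt B$, that equals $3/4$ for $Bu^2\le\Delta/2$ and $1/4$ for $Bu^2\ge\Delta$. By Jackson's theorem, it is approximated to within $1/12$ by an even polynomial of degree at most $C\sqrt B$. Substituting $x=Bu^2$, we obtain a polynomial in $x$ with values in $[2/3,1]$ on $[0,\Delta/2]$, and with values in $[0,1/3]$ on $[\Delta,B]$.

Compose it with the polynomial $y\mapsto\Pr[\mathrm{Binomial}(q,y)>q/2]$, where $q=\lceil CL\rceil$. By Hoeffding's inequality, the result is a polynomial $p$ of degree $\ell\le CL^{3/2}$ with $\|p(\widetilde H)-\widetilde P\|\le\eps/2$. We define $K=\Pi\,p(\widetilde H)\,\Pi$. Then $\|K-P\|\le\eps$.

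\subsection{Schmidt rank}

The range of $\Pi$ is a chain with two large end sites and $s-1$ ordinary sites. On this chain, $H_0$ is a sum of two on-site terms. The compression $\tilde k_i$ of $k_i$ has Schmidt rank at most $d^4$ at the bond $i\in I$.

For $\ell'\le\ell$, expand
\[
\Big(H_0-E_0+\sum_{i\in I}z_i\tilde k_i\Big)^{\ell'}=\sum_{\mathbf m}z^{\mathbf m}W_{\mathbf m}.
\]
There are at most $(\ell+1)^s$ multi-indices $\mathbf m$, and each of them has an entry $m_i\le\ell/s$. By interpolation in the other variables, $W_{\mathbf m}$ is a linear combination of at most $(\ell+1)^s$ operators of the following form: the coefficient of $z_i^{m_i}$ in $(Y+z_i\tilde k_i)^{\ell'}$, where $Y$ is the sum of an operator to the left and an operator to the right of the bond $i$.

Such a coefficient is a sum of at most $(\ell+1)^{m_i}$ words $Y^{a_0}\tilde k_iY^{a_1}\cdots\tilde k_iY^{a_{m_i}}$. The power $Y^a$ has Schmidt rank at most $a+1$ at the bond $i$. So each word has Schmidt rank at most $(\ell+1)^{m_i+1}d^{4m_i}$ there. Moving the cut from the bond $i$ to the boundary of $X$ costs a factor of at most $d^{4s}$.

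Setting all $z_i=1$ and summing over $\mathbf m$ and $\ell'$, we find that the logarithm of the Schmidt rank of $K$ is at most
\[
C(s+\ell/s)\log(\ell+1)\le CL^{3/4}\log L .
\]
This proves Proposition \ref{prop:agsp}. \qed

\section*{Data Availability}
This work is purely theoretical and uses no data.

\begin{thebibliography}{99}

\bibitem{abrahamsen} N. Abrahamsen, \emph{A polynomial-time algorithm for ground states of spin trees}, arXiv:1907.04862.

\bibitem{afj} I. Arad, R. Firanko and R. Jain, \emph{An area law for the maximally-mixed ground state in arbitrarily degenerate systems with good AGSP}, Proceedings of STOC 2024.

\bibitem{aklv} I. Arad, A. Kitaev, Z. Landau and U. Vazirani, \emph{An area law and sub-exponential algorithm for 1D systems}, arXiv:1301.1162.

\bibitem{akl} I. Arad, T. Kuwahara and Z. Landau, \emph{Connecting global and local energy distributions in quantum spin models on a lattice}, J. Stat. Mech. (2016) 033301.

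\bibitem{alvv} I. Arad, Z. Landau, U. Vazirani and T. Vidick, \emph{Rigorous RG algorithms and area laws for low energy eigenstates in 1D}, Commun. Math. Phys. 356 (2017), 65--105.

\bibitem{cdj} B. de Oliveira Carvalho, W. De Roeck and T. Jappens, \emph{Classification of symmetry protected states of quantum spin chains for continuous symmetry groups}, arXiv:2409.01112.

\bibitem{chubb} C. T. Chubb and S. T. Flammia, \emph{Computing the degenerate ground space of gapped spin chains in polynomial time}, Chicago J. Theoret. Comput. Sci. (2016).

\bibitem{dfc} W. De Roeck, M. Fraas and B. de O. Carvalho, \emph{Pure gapped ground states of spin chains are short-range entangled}, arXiv:2511.14699.

\bibitem{hastings} M. B. Hastings, \emph{An area law for one-dimensional quantum systems}, J. Stat. Mech. (2007) P08024.

\bibitem{hw} M. B. Hastings and X.-G. Wen, \emph{Quasiadiabatic continuation of quantum states: the stability of topological ground-state degeneracy and emergent gauge invariance}, Phys. Rev. B 72 (2005), 045141.

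\bibitem{huang} Y. Huang, \emph{A polynomial-time algorithm for the ground state of one-dimensional gapped Hamiltonians}, arXiv:1406.6355.

\bibitem{sie} D. Kim, Y. Kimura, H. Mackay, Y. Mitsuhashi, H. Nishikawa, C. Rubiliani, C. Shang, A. Ukai and T. Kuwahara, \emph{Spectral small-incremental-entangling: breaking quasi-polynomial complexity barriers in long-range interacting systems}, arXiv:2509.12014.

\bibitem{lvv} Z. Landau, U. Vazirani and T. Vidick, \emph{A polynomial time algorithm for the ground state of one-dimensional gapped local Hamiltonians}, Nature Physics 11 (2015), 566--569.

\bibitem{lr} E. H. Lieb and D. W. Robinson, \emph{The finite group velocity of quantum spin systems}, Commun. Math. Phys. 28 (1972), 251--257.

\bibitem{openai} OpenAI, \emph{A two-dimensional area law from a global spectral gap}, preprint (2026), github.com/openai/math.

\bibitem{osborne} T. J. Osborne, \emph{Efficient approximation of the dynamics of one-dimensional quantum spin systems}, Phys. Rev. Lett. 97 (2006), 157202.

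\bibitem{vidal} G. Vidal, \emph{Efficient classical simulation of slightly entangled quantum computations}, Phys. Rev. Lett. 91 (2003), 147902.

\end{thebibliography}

\end{document}
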